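\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Hyp}{\mathcal{H}^{\rm hyp}(4)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title{Large arithmetic orbits in $\Hyp$ are classified by Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every sufficiently large $n$, the primitive square-tiled surfaces with $n$ squares in $\Hyp$ form exactly four $\SL(2,\Z)$-orbits if $n$ is odd, and exactly three if $n$ is even, as conjectured by Delecroix and Leli\`evre.

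Together with theorems of Nguyen--Wright and Matheus--Nguyen--Wright, this lists all $\GL^+(2,\R)$-orbit closures in $\Hyp$, apart from finitely many closed orbits.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General motivation}
Let $\Hyp$ be the space of hyperelliptic translation surfaces of genus three with one zero. Nguyen and Wright \cite{NW} proved that each $\GL^+(2,\R)$-orbit in $\Hyp$ is closed or dense. To turn this dichotomy into a classification one must list the closed orbits. By a theorem of Matheus, Nguyen and Wright \cite{NW,MW}, all but finitely many of them contain a square-tiled surface. So the main task is to decide when two square-tiled surfaces lie in the same orbit.

\subsection{Background}
A surface $X\in\Hyp$ is a \emph{primitive square-tiled surface} if its periods generate $\Z^2$. Its area $n$ is then its number of squares. A closed orbit containing such a surface is called \emph{arithmetic}, and it contains exactly one $\SL(2,\Z)$-orbit of them.

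Integration from the zero gives a covering $X\to\R^2/\Z^2$, which sends the seven regular Weierstrass points to $2$-torsion points. The \emph{type} of $X$ is $(n_0;n_1,n_2,n_3)$, where $n_0$ of the seven lie over the origin and $n_1\ge n_2\ge n_3$ lie over the other three $2$-torsion points. The type is constant on $\SL(2,\Z)$-orbits. This invariant goes back to Kani \cite{Ka} and Hubert--Leli\`evre \cite{HL}. On the basis of computer experiments, Delecroix and Leli\`evre conjectured that in $\Hyp$ it is a complete invariant for $n>8$; see \cite[\S6]{MMY}.

\subsection{Recent progress}
The result of \cite{NW} was extended to the other component of $\mathcal H(4)$ in \cite{ANW}, and to all hyperelliptic components by Apisa \cite{Ap}. Lee \cite{Lee} has classified the algebraically primitive closed orbits in $\mathcal H^{\rm hyp}(2g-2)$ for $g\ge5$. These results do not distinguish arithmetic orbits from one another.

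The arithmetic orbits in $\mathcal H(2)$ were classified by Hubert and Leli\`evre for prime $n$ \cite{HL}, and by McMullen for all $n$ \cite{Mc}. Lanneau and Nguyen treated the Prym locus of $\mathcal H(4)$ \cite{LN}, and Duryev obtained partial results in $\mathcal H(1,1)$ \cite{Du}. We know of no earlier classification, even for an infinite set of values of $n$, in a whole component of a stratum of genus greater than two.

\subsection{Statement of result}

\begin{Theorem}\label{T:main}
There is an $n_0$ such that for all $n\ge n_0$, two primitive square-tiled surfaces in $\Hyp$ with $n$ squares lie in the same $\SL(2,\Z)$-orbit if and only if they have the same type. The types that occur are exactly
\begin{align*}
&(4;1,1,1),\quad (2;3,1,1),\quad (0;5,1,1),\quad (0;3,3,1) &&\text{if $n$ is odd},\\
&(3;2,2,0),\quad (1;4,2,0),\quad (1;2,2,2) &&\text{if $n$ is even}.
\end{align*}
\end{Theorem}

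Write $\mathcal C(n,\tau)$ for the closed orbit with $n\ge n_0$ squares and type $\tau$. With the results quoted above, we get the following sharpening of the main theorem of \cite{NW}.

\begin{Corollary}
Apart from finitely many closed orbits, the $\GL^+(2,\R)$-orbit closures in $\Hyp$ are $\Hyp$ itself and the pairwise distinct orbits $\mathcal C(n,\tau)$.
\end{Corollary}

Our $n_0$ is ineffective, because the proof uses \cite{EMM}. So we do not reach the conjectured range $n>8$: finitely many values of $n$ remain.

\subsection{Method}
We describe a surface as two slit tori joined by a parallelogram. Nguyen \cite{Ng} used closely related decompositions. Our moves between such descriptions are analogues of McMullen's butterfly moves \cite{Mc}, and are related to the diagonal changes of \cite{DU}.

The useful feature of genus three is that the complement of a slit torus has genus one. The cylinders parallel to the slit are therefore governed by a greatest common divisor of cross products of periods. Using the dichotomy of \cite{NW}, we find in every large orbit a description in which this divisor is at most a small power of $n$. Polynomially many moves are then available, and a sieve makes the divisor equal to a fixed constant. This leads to cusps that are easy to compare.

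\section{Fundamental results}

Throughout we fix
$$\ell_1=101,\qquad \ell_2=103,\qquad Q=8\ell_1^2\ell_2^2,\qquad \delta=1/100.$$
We write $u\times v=\det(u,v)$. For a collection of integers or integer vectors, $c(\cdot)$ denotes the greatest common divisor of all their coordinates. A class in $(\Z/Q)^2$ is \emph{primitive} if it is nonzero modulo each prime dividing $Q$.

\subsection{Closed invariant sets}
By \cite[Theorem 2.2]{EMM}, a closed $\SL(2,\R)$-invariant set of unit area surfaces is a finite union of orbit closures. Combined with \cite[Theorem 1.1]{NW}, this gives the following.

\begin{Theorem}[Eskin--Mirzakhani--Mohammadi, Nguyen--Wright]\label{T:NW}
Every proper closed $\SL(2,\R)$-invariant subset of the unit area locus of $\Hyp$ is a finite union of closed orbits.
\end{Theorem}

\subsection{Level structures}
A path from the zero to a regular Weierstrass point, together with its image under the hyperelliptic involution, defines a class in $H_1(X,\Z/2)$. It is classical that the seven classes $\gamma_j$ so obtained span $H_1(X,\Z/2)$, have sum zero, and have pairwise intersection numbers $1$.

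A \emph{level structure} on $X$ is a surjection $\chi:H_1(X,\Z)\to(\Z/Q)^2$. Its \emph{area} is the cup product of its two coordinates. Its \emph{profile} is the multiset of the seven vectors $\chi(\gamma_j)\in(\Z/2)^2$. Let $\widetilde{\mathcal H}$ be the space of unit area surfaces in $\Hyp$ with a level structure. It is a finite cover of the unit area locus, and $\SL(2,\R)$ acts on it.

A primitive square-tiled surface has a level structure given by its periods modulo $Q$. Its type is its profile up to the action of $\SL(2,\Z/2)$. The vectors of the profile span $(\Z/2)^2$ and have sum zero, so the type is one of the seven in Theorem~\ref{T:main}. The profile determines the area modulo $2$, so the type determines the parity of $n$.

\begin{Lemma}\label{L:components}
Points of $\widetilde{\mathcal H}$ whose level structures have the same area and profile lie in the same connected component.
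\end{Lemma}

\begin{proof}
By A'Campo's theorem \cite{AC}, the monodromy group of the family $y^2=P(x)$, $\deg P=7$, contains the level two congruence subgroup of $\Sp(6,\Z)$ and induces all permutations of the $\gamma_j$. So we may assume that the two level structures $(x,y)$ and $(x',y')$ are on the same surface and agree modulo $2$. Since $\Sp(6,\Z)\to\Sp(6,\Z/Q)$ is onto, it suffices to match them modulo each prime power, by a matrix that is trivial modulo $2$.

Modulo an odd prime, use Witt's theorem. Next suppose $(x',y')\equiv(x,y)+q^j(\xi,\zeta)$ modulo $q^{j+1}$, with $j\ge1$. Equality of areas gives $\la\xi,y\ra\equiv\la\zeta,x\ra$ modulo $q$. As $x,y$ are independent modulo $q$, there is a matrix $A$ with $\la A\,\cdot,\cdot\ra$ symmetric, $Ax\equiv\xi$ and $Ay\equiv\zeta$. Then $I+q^jA$ is symplectic modulo $q^{j+1}$ and matches the two pairs.
\end{proof}

\begin{Proposition}\label{P:dense}
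A nonempty open subset of a component of $\widetilde{\mathcal H}$ meets all but finitely many of the closed orbits in that component.
\end{Proposition}

\begin{proof}
Let $F$ be the closure of the union of infinitely many closed orbits in the component. By Theorem~\ref{T:NW}, $F$ projects onto the unit area locus, so $F$ has interior. The boundary of $F$ projects to a closed, invariant, nowhere dense set. Hence it lies in finitely many closed orbits. These have dimension $3$ and cannot disconnect a manifold of dimension $11$. So $F$ is the whole component.
\end{proof}

\subsection{Greatest common divisors}
Let $g:\Z^r\to\Z^s$ be an affine map and let $N$ be an integer with $0<|N|\le n^{10}$. The \emph{excess} of $(g,N)$ at $x\in\Z^r$ is the positive integer
$$c(N,g(x))\big/c(N,g(\Z^r)).$$
A prime $q$ can divide the excess only if $q\mid N$. Even then, it does so only for $x$ in a proper affine subspace modulo $q$.

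\begin{Lemma}\label{L:short}
There is a constant $R_0$ such that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] Given two pairs $(g,N)$ with $r=1$, every class modulo $Q$ contains an integer in $[1,R_0]$ at which both have excess at most $n^\delta$.
\item[(b)] Given a pair $(g,N)$ with $r=2$, every primitive class modulo $Q$ contains a primitive vector in $[1,R_0]^2$ at which the excess is at most $n^{2\delta}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $r=1$ and $b=10/\delta+1$. Each excess divides $N$, and the excesses at $m$ and $m'$ have greatest common divisor dividing $m-m'$. If $b$ integers in $[1,R_0]$ had excess greater than $n^\delta$, taking the least common multiple would give $n^{b\delta}\le R_0^{b^2}n^{10}$. This is false for large $n$. So (a) holds once $R_0\ge2bQ$.

For $r=2$, apply this bound first to the map $j\mapsto g(0,j)$ and the integer $c(N,g(1,0)-g(0,0))$, and then along each row. At most $2bR_0$ points of $[1,R_0]^2$ have excess greater than $n^{2\delta}$. The primitive vectors in a primitive class have positive density, so (b) holds if $R_0$ is large.
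\end{proof}

\begin{Lemma}\label{L:sieve}
Let $n$ be large and $0<|N|\le n^{10}$. Let $q$ range over the primes dividing $N$ but not $Q$.
\begin{enumerate}
\item[(a)] Forbid at most $\min(3,q-1)$ classes modulo each $q$. Then every class modulo $Q$ contains an integer in $[1,n^\delta]$ avoiding all of them.
\item[(b)] Forbid, in each $(\Z/q)^2$, at most one line through the origin and at most one further affine line. Then every primitive class modulo $Q$ contains a primitive vector in $[1,n^\delta]^2$ avoiding all of them.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\nu$ be the number of primes $q$, so that $4^\nu=n^{o(1)}$. By inclusion--exclusion, the number of integers as in (a) is at least $4^{-\nu}n^\delta/Q-O(4^\nu)$, which is positive. The same argument works with $n^{11}$ in place of $n^{10}$.

For (b), use (a) to choose the second coordinate $j_2$ so as to avoid the forbidden lines on which it is constant. Then choose $j_1$. At most two classes are excluded for each prime $q\nmid Q$ dividing $Nj_2$, counting the class $j_1\equiv0$ when $q\mid j_2$.
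\end{proof}

\section{Splittings and moves}

\subsection{Splittings}
A \emph{splitting} is a tuple $(\Lambda_1,J_1,J_2,\Lambda_2)$ of two lattices and two vectors in $\R^2$, such that $p=J_1\times J_2>0$ and the closed segment $[0,J_i]$ embeds in $\R^2/\Lambda_i$. Slit each torus along this segment. Glue the two banks of the $i$-th slit to the two sides parallel to $J_i$ of the parallelogram spanned by $J_1,J_2$.

The resulting surface has one cone point, of angle $10\pi$. Its area is $a_1+p+a_2$, where $a_i$ is the covolume of $\Lambda_i$. Rotation by $\pi$ fixes the cone point, the center of the parallelogram, and three points in each torus. So the surface lies in $\Hyp$. If it is a primitive square-tiled surface, its profile consists of the reductions modulo $2$ of
\begin{equation}\label{E:profile}
J_1+J_2\quad\text{and}\quad J_i+u\qquad(i=1,2,\quad 0\ne u\in\Lambda_i/2\Lambda_i).
\end{equation}

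A \emph{marked} splitting includes a positively oriented basis of each $\Lambda_i$. Its six vectors are the periods of a symplectic basis of homology. They are therefore local coordinates on $\Hyp$.

We call the tori \emph{left} and \emph{right}. The splitting $(\Lambda_2,J_2,-J_1,\Lambda_1)$ gives the same surface, so everything done on the right can also be done on the left. When working on the right we write $J=J_1$ and $K=J_2$. For $u,v\in\Lambda_2$ put $\la v,u\ra=(v\times u)/a_2\in\Z$.

\subsection{Moves}

\begin{Lemma}\label{L:move}
Let $v$ be a primitive vector of $\Lambda_2$ and let $m\in\Z$. Suppose that
\begin{equation}\label{E:allowed}
0<K\times v<a_2,\qquad -p<m\,J\times v<K\times v.
\end{equation}
Put
$$K'=K+m(v-J),\qquad \Lambda_2'=\{u+m\la v,u\ra J: u\in\Lambda_2\}.$$
Then $(\Lambda_1,J,K',\Lambda_2')$ is a splitting of the same surface, with $p'=p+m\,J\times v$ and $a_2'=a_2-m\,J\times v$.
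\end{Lemma}

\begin{proof}
Choose $u\in\Lambda_2$ with $\la v,u\ra=1$. Cut the right slit torus along the closed geodesics in direction $v$ through the ends of the slit. We get a parallelogram spanned by $K,v$, and a cylinder with circumference vector $v$ and crossing vector $u+K$.

The parallelograms spanned by $J,K$ and by $K,v$ are glued along their $K$-sides into an annulus. Its universal cover is the region between a broken line with alternating edges $-J,v$ and the translate of this line by $K$. The broken line is invariant under translation by $v-J$, so its translates by $K$ and by $K'$ coincide. By \eqref{E:allowed}, $J\times K'>0$ and $K'\times v>0$. So the annulus is also the union of parallelograms spanned by $J,K'$ and by $K',v$. The second of these and the cylinder form a torus slit along $K'$. Its lattice is generated by $v$ and $u+K-K'$, and so equals $\Lambda_2'$.
\end{proof}

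We call this the \emph{move} $(v,m)$, and say that it is \emph{allowed} if \eqref{E:allowed} holds. Its inverse is $(v,-m)$. It preserves the groups $J\times\Lambda_2$ and $\Lambda_2+\Z J+\Z K$. We identify $\Lambda_2'$ with $\Lambda_2$ by the formula in the lemma; this preserves $\la\cdot,\cdot\ra$.

Any sequence of moves on the right has the form
\begin{equation}\label{E:formal}
K\mapsto K+z-\gamma J,\qquad u\mapsto u+\la z,u\ra J,
\end{equation}
with $(z,\gamma)\in\Lambda_2\times\Z$. Indeed, one move has $(z,\gamma)=(mv,m)$, and $(z,\gamma)$ followed by $(z',\gamma')$ is $(z+z',\gamma+\gamma'-\la z,z'\ra)$. It follows by induction that
\begin{equation}\label{E:parity}
\gamma\text{ is even if and only if }z\in2\Lambda_2.
\end{equation}
In particular, a move $(w,k)$ followed by a move $(v,m)$ has
\begin{equation}\label{E:two}
z=kw+mv,\qquad \gamma=m+k(1-\la w,z\ra).
\end{equation}

\begin{Lemma}\label{L:Euclid}
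Suppose that $J\times\Lambda_2=\eta\Z$ with $\eta>0$, and that $p\notin\eta\Z$. Then moves on the right reduce $p$ to its remainder in $(0,\eta)$.
\end{Lemma}

\begin{proof}
Suppose $p>\eta$. The linear forms $J\times\cdot$ and $K\times\cdot$ have determinant $pa_2$ on $\Lambda_2$. By Minkowski's theorem there is a primitive $v\in\Lambda_2$ with $|J\times v|\le p$ and $0\le K\times v<a_2$. We have $K\times v\ne0$ because the slit is embedded, and $|J\times v|\ne p$ because $p\notin\eta\Z$. Also $J\times v\neq0$, since a primitive vector parallel to $J$ has $|K\times v|=a_2p/\eta>a_2$. So one of the moves $(v,\pm1)$ is allowed and lowers $p$ by a positive multiple of $\eta$. Repeat.
\end{proof}

\subsection{Finding many moves}

\begin{Definition}
A splitting is \emph{$R$-flexible on the right} if moves on the right lead to a splitting $(\Lambda_1,J,K_0,\Lambda_0)$ with a primitive vector $w\in\Lambda_0$ that has the following property. Every class modulo $Q$ contains a $k$ such that
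\begin{itemize}
\item the move $(w,k)$ is allowed, and
\item the resulting right lattice has a basis $f_1,f_2$ for which every move $(j_1f_1+j_2f_2,m)$, with $1\le j_1,j_2,m\le R$ and $\gcd(j_1,j_2)=1$, is allowed and leaves a right torus of area greater than $0.99\,a_2$.
\end{itemize}
Here $a_2$ refers to the original splitting. We fix one $k$ and one basis for each class. The finitely many splittings so obtained are the \emph{outcomes}, and passing to one of them is an \emph{$R$-round}.
\end{Definition}

Flexibility is an open, $\GL^+(2,\R)$-invariant condition.

\begin{Lemma}\label{L:flex}
Let $R\ge1$. Suppose that $J\times\Lambda_2=\eta\Z$, that $p/\eta$ is rational with reduced denominator $d\ge2$, and that $a_2\ge10^7QR^4d\eta$. Then the splitting is $R$-flexible on the right.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{L:Euclid}. Now $p=\rho\eta$ with $\rho=r/d$ and $0<r<d$, and the right torus has area $a\ge a_2$. The vector $w=-(a/\eta)J$ is primitive in the right lattice, and $K\times w=\rho a$. So every move $(w,k)$ is allowed and preserves $a$, $p$ and $K\times w$.

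Complete $w$ to a basis by a vector $f$ with $J\times f=\eta$. The move $(w,k)$ replaces $K$ by $K+k(w-J)$ and $f$ by $f-kJ$. It therefore lowers $K\times f$ by $k(a+\eta-p)$. Consider
$$\sigma=\frac{K\times f}{\rho a}\pmod 1.$$
Increasing $k$ by $rQ$ lowers $\sigma$ by $Q(d-r)\eta/a$ modulo $1$. This amount is positive and smaller than $\varepsilon=1/(1000R)$. So each class modulo $Q$ contains a $k$ for which $\sigma\in[\varepsilon,2\varepsilon]$.

After this move, choose $f_1\in f+\Z w$ with $K\times f_1=\sigma\rho a$, and put $f_2=(\lceil1/\sigma\rceil+1)f_1-w$. Then $K\times f_2\in[\sigma\rho a,2\sigma\rho a]$. For $v=j_1f_1+j_2f_2$ and $1\le j_1,j_2,m\le R$ we get
$$0<m\,J\times v\le3R^2\eta/\varepsilon<2\varepsilon\rho a\le K\times v\le6R\varepsilon a<0.01\,a.$$
This gives \eqref{E:allowed} and the bound on the area.
\end{proof}

\begin{Corollary}\label{C:open}
There is a nonempty open $\GL^+(2,\R)$-invariant set $\mathcal U$ of marked splittings with the following properties. Each torus has more than $45\%$ of the total area. Four successive $R_0$-rounds can be performed, on the right, left, right and left, whichever outcomes are chosen.
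\end{Corollary}

\begin{proof}
Splittings that are $R_0$-flexible on the right are dense. Indeed, perturb $J$ to be parallel to a very long primitive vector of $\Lambda_2$, so that $\eta$ is very small. Then perturb $K$ so that $p/\eta\in\frac12+\Z$, and apply Lemma~\ref{L:flex}. The same holds on the left.

There are countably many sequences of moves. Each is an invertible linear map defined on an open set of marked splittings. By Baire's theorem, there is a splitting with the required areas such that everything obtained from it by moves is $R_0$-flexible on both sides. All possible outcomes of four rounds involve only finitely many strict inequalities, and these persist in a neighborhood.
\end{proof}

\section{Standard cylinder decompositions in $\Hyp$}

\subsection{Good splittings}
Let $\mathbf a=(1,0)$, $\mathbf b=(0,1)$, $\mathbf c=(1,1)$ in $V=(\Z/2)^2$. To each type we attach two subgroups of $V$:
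$$\begin{array}{c|cccc|ccc}
&(4;1,1,1)&(2;3,1,1)&(0;5,1,1)&(0;3,3,1)&(3;2,2,0)&(1;4,2,0)&(1;2,2,2)\\ \hline
V_1&\la\mathbf a\ra&\la\mathbf a\ra&\la\mathbf b\ra&\la\mathbf c\ra&\la\mathbf a\ra&\la\mathbf b\ra&\la\mathbf c\ra\\
V_2&\la\mathbf b\ra&\la\mathbf a\ra&\la\mathbf a\ra&\la\mathbf c\ra&V&V&V
\end{array}$$
By \eqref{E:profile}, a splitting that reduces to $(V_1,\mathbf a,\mathbf b,V_2)$ modulo $2$ has the indicated type. Let $\alpha_i\in\{1,2\}$ be the index of $V_i$.

For the rest of the paper, fix a type and a large $n$ with $n-\alpha_1-\alpha_2$ odd. This is the parity in Theorem~\ref{T:main}. Write $i'=3-i$. Let $e_i=1$ if $V_{i'}$ is generated by $\mathbf a$ (for $i=1$) or by $\mathbf b$ (for $i=2$), and let $e_i=0$ otherwise. Put $H_i=2^{e_i}\ell_i$.

Let $E_i$ be the set of integers $0<h<H_i$ such that
\begin{gather*}
h\equiv n-\alpha_i-H_i\pmod{2^{e_i+2}},\qquad h\equiv-H_i\pmod3,\\
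h\not\equiv0,\,n\pmod{\ell_i},\qquad h\not\equiv n,\,n+H_i\pmod{\ell_{i'}}.
\end{gather*}
The first line has eight or nine solutions, which are distinct modulo $\ell_1$ and modulo $\ell_2$. So $E_i$ has at least four elements.

For a splitting of a square-tiled surface put
$$\eta_i=c(J_i\times\Lambda_{i'}),\qquad r_i=c(J_i\times\Lambda_i).$$

\begin{Definition}
A splitting of a primitive square-tiled surface with $n$ squares is \emph{good} if, for $i=1,2$,
\begin{enumerate}
\item[(G1)] it reduces to $(V_1,\mathbf a,\mathbf b,V_2)$ modulo $2$, and $a_i\equiv\alpha_i\pmod8$;
\item[(G2)] $\ell_i$ divides $\eta_i$ exactly once, $\ell_i\nmid c(\Lambda_{i'})$, and $p\equiv h_i\pmod{\ell_i}$ for some $h_i\in E_i$.
\end{enumerate}
\end{Definition}

These conditions depend only on the six vectors modulo $Q$. In a good splitting, $\Lambda_{i'}$ reduces modulo $\ell_i$ to the line through $J_i$. Hence $a_{i'}\equiv0$ and $a_i\equiv n-h_i\not\equiv0$ modulo $\ell_i$. It follows that
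\begin{equation}\label{E:good}
c(J_i),\ c(\Lambda_i),\ \eta_i/H_i\ \text{ are integers prime to }Q,\qquad r_i\text{ is prime to }\ell_1\ell_2.
\end{equation}
Also $p\equiv h_i\pmod{H_i}$, since both are odd when $e_i=1$.

\subsection{Standard tori}
Call a pair of positive integers $(a,h)$ \emph{$i$-admissible} if $h\in E_i$,
$$a\equiv\alpha_i\pmod 8,\qquad a\equiv n-h\pmod{\ell_i},\qquad a\equiv0\pmod{\ell_{i'}},$$
and no prime $q\nmid Q$ divides any of
\begin{equation}\label{E:gcds}
\gcd(a,S(S+1)),\quad \gcd(h,S+1),\quad \gcd(H_i-h,S),\qquad\text{where } S=\frac{n-a-h}{H_i}.
\end{equation}
By the definition of $E_i$, the number $S$ is then an integer with $S\equiv1\pmod4$, and neither $\ell_1$ nor $\ell_2$ divides the numbers \eqref{E:gcds}.

For given $h$, the condition at $q\nmid Q$ forbids the class $a\equiv0$ if $q\mid(n-h)(n-h+H_i)$. It forbids one further class if $q\mid h(H_i-h)$, in which case $q\ge5$. It forbids nothing else. So by Lemma~\ref{L:sieve} there are $i$-admissible pairs with $a\le n^\delta$.

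\begin{Definition}
The $i$-th torus of a good splitting is \emph{standard}, with parameters $(a_i,h_i)$, if $\eta_i=H_i$, the integer $r_i$ has no odd prime factor, and $(a_i,h_i)$ is $i$-admissible.
\end{Definition}

\begin{Proposition}\label{P:unique}
Suppose that two surfaces have good splittings whose $i$-th tori are standard with the same parameters $(a,h)$. Then they lie in the same $\SL(2,\Z)$-orbit.
\end{Proposition}

\begin{proof}
We treat $i=1$. The case $i=2$ is the same after exchanging the sides and rotating. Since $c(J)$ divides $\eta_1=H_1$ and is prime to $Q$, the vector $J$ is primitive. Applying matrices congruent to the identity modulo $2$, we may assume $J=(1,0)$ on both surfaces.

Write $H=H_1$ and $r=r_1$. As $r\mid a$, we have $r\in\{1,2\}$, and $r$ is determined by $V_1$. By Lemma~\ref{L:Euclid}, each surface has a splitting with
$$\Lambda_1=\Z(a/r,0)+\Z(t,r),\qquad K=(x,h),\qquad \Lambda_2=\Z(S,0)+\Z(s,H).$$
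The move $((-S,0),-1)$ adds $(S+1,1)$ to $(x,s)$. So the surface is determined by
$$(t,\ x,\ s-x)\in\Z/(a/r)\times\Z/(S+1)\times\Z/S.$$
These are the twists of its three horizontal cylinders.

The shear $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ adds $2(r,h,H-h)$ to this triple. None of the three moduli is divisible by $4$. By admissibility, their odd parts are pairwise coprime, and are prime to $r$, $h$ and $H-h$ respectively. By the Chinese remainder theorem, the orbit of the triple under the shear is determined by the parity of $x$ and, if $a/r$ is even, the parity of $t$.

If $a/r$ is even, then $r=1$ and $V_1$ is generated by $(t,1)$. This determines the parity of $t$. The two surfaces have the same profile, and their left tori contribute the same three vectors to it. As $S$ is odd, \eqref{E:profile} shows that the other four vectors are
$$(x+1,h),\quad(x+1,h),\quad(0,H+h),\quad(1,H+h).$$
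So the parity of $x$ is the same on both surfaces.
\end{proof}

\begin{Proposition}\label{P:exist}
For $i=1,2$, let $(a_i,h_i)$ be $i$-admissible, with $a_1+a_2<n$. Then there is a good splitting in which both tori are standard with these parameters.
\end{Proposition}

\begin{proof}
Put $p=n-a_1-a_2$. It is odd and congruent to $h_i$ modulo $\ell_i$. Take the primitive vectors $J_1=(1,0)$ and $J_2=(2,p)$. We define $\Lambda_i\subset\Z^2$, of index $a_i$, by its completions.

At $2$, take the preimage of $V_i$. At an odd prime $q\mid a_i$, take $\Z_qu+a_i\Z_q^2$, with $u$ chosen as follows. If $q=\ell_{i'}$, let $u=J_{i'}+qJ_i$. Otherwise let $u$ be any vector that is parallel to neither $J_1$ nor $J_2$ modulo $q$.

Then $\eta_i=H_i$, and $r_i$ has no odd prime factor. The slits are embedded, because $J_i$ is primitive and does not lie in $\Lambda_i$ modulo $\ell_{i'}$. The periods generate $\Z^2$, because $\gcd(p,r_1)=1$. Conditions (G1) and (G2) hold by construction.
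\end{proof}

In particular, every type occurs for all large $n$ of the stated parity. Since the type determines the parity of $n$, it does not occur for the other parity.

\begin{Corollary}\label{C:one}
All surfaces having a good splitting with a standard right torus of area at most $2n/3$ lie in one $\SL(2,\Z)$-orbit.
\end{Corollary}

\begin{proof}
Fix a $1$-admissible pair $(a_1,h_1)$ with $a_1\le n^\delta$. Suppose $X$ has a standard right torus with parameters $(a_2,h_2)$, where $a_2\le 2n/3$. By Proposition~\ref{P:unique} with $i=2$, $X$ lies in the orbit of the surface that Proposition~\ref{P:exist} builds from these two pairs. By Proposition~\ref{P:unique} with $i=1$, this orbit depends only on $(a_1,h_1)$.
\end{proof}

\section{Large arithmetic orbits in $\Hyp$}

It remains to find a standard torus in every orbit. To the left torus of a good splitting we attach the integers
$$\eta=\eta_1/H_1,\qquad L=c(J_1),\qquad t=c(\Lambda_1),\qquad y=c(J_1,J_2,\Lambda_2),$$
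and we do the same symmetrically for the right torus. By \eqref{E:good}, all of them are prime to $Q$.

\begin{Proposition}\label{P:round}
Consider a good splitting whose left torus has invariants $(\eta,L,t,y)$. Denote by $(\eta',L',t',y')$ the invariants of the right torus of a good outcome of a round on the right.
\begin{enumerate}
\item[(a)] If the splitting is $R_0$-flexible on the right, there is a good outcome with
\begin{equation}\label{E:rec}
y'\le\theta,\qquad L'\le\theta y,\qquad t'\le\theta L,\qquad \eta'\le\theta ty,
\end{equation}
where $\theta=n^{3\delta}$.
\item[(b)] If it is $n^\delta$-flexible on the right, the same holds with $\theta=1$.
\item[(c)] If it is $n^\delta$-flexible on the right and $\eta=t=y=1$, there is a good outcome whose right torus is standard.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $K_0,\Lambda_0,w$ be as in the definition of flexibility.

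\medskip\noindent{\bf Step 1: the primes dividing $Q$.}
We find classes of $k,v,m$ modulo $Q$, with $v$ primitive, for which $(w,k)$ followed by $(v,m)$ gives a good splitting. The effect of these two moves is given by \eqref{E:formal} and \eqref{E:two}.

\emph{Modulo $8$.} The original splitting is obtained from $(K_0,\Lambda_0)$ by some $(z,\gamma)$ satisfying \eqref{E:parity}. Take $k\equiv0$ if $z\notin2\Lambda_0$, and $k\equiv1$ otherwise. In both cases $m\equiv\gamma-k(1-\la w,z\ra)$ is odd, and $v\equiv(z-kw)/m$ is nonzero in $\Lambda_0/2\Lambda_0$. With these choices the outcome is congruent to the original splitting modulo $8$. So (G1) holds.

\emph{Modulo $\ell_1^2$.} Moves on the right preserve $\eta_1$, and preserve $p$ modulo $\ell_1$. Take $k\equiv0$ and $v\equiv w$. Take $m\equiv0$ if $\ell_1\nmid c(\Lambda_0)$, and $m\equiv1$ otherwise. Since $\ell_1\nmid c(J)$, the new right lattice is nonzero modulo $\ell_1$. So (G2) holds for $i=1$.

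\emph{Modulo $\ell_2^2$.} Since $\ell_2\nmid\eta_1$, the $z\in\Lambda_0$ for which $J\times(K_0+z)$ is congruent modulo $\ell_2$ to an element of $E_2$ form at least four parallel lines in $\Lambda_0/\ell_2\Lambda_0$. Choose such a $z$ with $\la w,z\ra\not\equiv0,1\pmod{\ell_2}$. The original vectors $J,K$ are a basis modulo $\ell_2^2$. So $K_0+z-\gamma J\equiv\lambda K$ for some $\gamma$ and some unit $\lambda$. Choose $k$ so that $m\equiv\gamma-k(1-\la w,z\ra)$ is a unit, and put $v\equiv(z-kw)/m$. This class is primitive, because $\la w,v\ra$ is a unit. The outcome has $K'\equiv\lambda K$ and the same $\Lambda_1$. So (G2) holds for $i=2$.

\medskip\noindent{\bf Step 2: three excesses.}
Perform the move $(w,k)$, and denote the result again by $(\Lambda_1,J,K,\Lambda_2)$. The lattice $\Lambda=\Lambda_2+\Z J+\Z K$ is unchanged, so $c(\Lambda)=y$. Since $\Lambda_1+\Lambda=\Z^2$, we have
$$\gcd(t,y)=1,\qquad c(\Lambda_1\times\Lambda)=ty.$$
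Indeed, modulo a prime, either one of the two lattices vanishes and the other is everything, or they contain a pair of independent vectors.

Let $u_1,u_2$ be a basis of $\Lambda_1$, and put $\phi(x)=(u_1\times x,u_2\times x)$. We choose first $v$ and then $m$, in the classes of Step 1, using the following pairs $(g,N)$:
\begin{enumerate}
\item[(1)] $g(v)=\phi(v-J)$ for $v\in\Lambda_2=\Z f_1+\Z f_2$, with $N=c(\phi(K))$;
\item[(2)] $g(m)=\phi(K+m(v-J))$, with $N=a_1\,K\times(v-J)$;
\item[(3)] $g(m)=u+mJ$, where $\la v,u\ra=1$, with $N=c(v)$.
\end{enumerate}
Each $N$ is positive and at most $n^2$. In (2), $N$ is up to sign the determinant of $g(m)$ and $\phi(v-J)$, so $c(g(m))$ divides $N$.

In (1) we have $c(N,g(\Lambda_2))=c(\Lambda_1\times\Lambda)=ty$. Therefore, if $d_1,d_2,d_3$ are the three excesses,
$$H_2\eta'=c(\phi(K'))=ty\,d_1d_2,\qquad t'=c(v,u+mJ)\ \text{ divides }\ Ld_3.$$
Write $\eta'=tyd$, where $d=d_1d_2/H_2$ is an integer prime to $Q$. Since $tL'$ divides $c(\phi(K'))$ and is prime to $Q$, we get $L'\mid yd$. Since $y'$ divides both $t$ and $L'$, we get $y'\mid d$.

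For (a), Lemma~\ref{L:short} gives $d_1\le n^{2\delta}$ and $d_2,d_3\le n^\delta$. This proves \eqref{E:rec}.

For (b), use Lemma~\ref{L:sieve} to ensure that no prime $q\nmid Q$ divides $d_1d_2d_3$. For each $q$ this forbids at most one line for $v$ and two classes for $m$. Then $d=1$ and $t'\mid L$, which proves \eqref{E:rec} with $\theta=1$.

\medskip\noindent{\bf Step 3: proof of (c).}
Step 1 fixes the parameter $h=h_2\in E_2$ of the outcome. Choose $v$ as in (b), and require in addition that $q\nmid J\times v$ for each prime $q\nmid Q$ dividing $a_2h(H_2-h)$. Since $\eta=1$, this forbids one line through the origin, so Lemma~\ref{L:sieve}(b) applies.

Recall that $a_2'=a_2-m\,J\times v$. We disregard the pair (3), and impose the following conditions on $m$ at the primes $q\nmid Q$:
\begin{itemize}
\item $q\nmid d_2$;
\item $q\nmid a_2'$, if $q$ divides $(n-h)(n-h+H_2)(a_2-K\times v)$;
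\item $a_2'$ avoids the further class forbidden by admissibility, if $q\mid h(H_2-h)$.
\end{itemize}
By the choice of $v$, each condition forbids at most one class. The last does not occur for $q=3$. So Lemma~\ref{L:sieve}(a) provides such an $m$.

Now $\eta'=1$, the vector $K'$ is primitive, and $(a_2',h)$ is $2$-admissible. Suppose that an odd prime $q$ divides $c(K'\times\Lambda_2')$. Then $q\nmid Q$ by \eqref{E:good}. Modulo $q$, the lattice $\Lambda_2'$ lies in the line through $K'$, so $q\mid a_2'$. Hence $q$ divides $a_2'-K'\times v=a_2-K\times v$, contrary to the second condition. So the right torus is standard.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The types that occur were determined after Proposition~\ref{P:exist}. Let $X$ be a primitive square-tiled surface with $n$ squares and the given type. We show that for large $n$ it lies in the orbit of Corollary~\ref{C:one}.

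Mark a good splitting given by Proposition~\ref{P:exist}, and let $\beta$ be its six vectors modulo $Q$. On each unit area surface with a splitting in $\mathcal U$, define a level structure by assigning the values $\beta$ to the corresponding basis of homology. This gives a nonempty open subset of $\widetilde{\mathcal H}$. Its level structures have area $n$ modulo $Q$, and the same profile as a good splitting.

After applying an element of $\SL(2,\Z)$, we may assume that $X$ has this profile too. By Lemma~\ref{L:components}, the rescaled surface $X$, with its own level structure, lies in the same component as the open set. There are only finitely many possible $\beta$. So by Proposition~\ref{P:dense}, if $n$ is large, the orbit of this point meets the open set. Transporting the splitting back to $X$, we find that $X$ has a marked splitting in $\mathcal U$ congruent to $\beta$. This splitting is good.

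We now perform nine rounds, alternately on the right and on the left. Both tori keep area greater than $0.99^5\cdot0.45\,n>n/3$. Let $(\eta^{(j)},L^{(j)},t^{(j)},y^{(j)})$ be the invariants of the torus produced in round $j$, and put $\theta=n^{3\delta}$.

Rounds $1$ to $4$ are possible by Corollary~\ref{C:open}, and we choose their outcomes by Proposition~\ref{P:round}(a). As long as the rounds satisfy \eqref{E:rec}, we have
$$y^{(j)}\le\theta\ \ (j\ge1),\qquad L^{(j)}\le\theta^2\ \ (j\ge2),\qquad t^{(j)}\le\theta^3\ \ (j\ge3),\qquad \eta^{(j)}\le\theta^5\ \ (j\ge4).$$
So after each round $j\ge4$, the torus just produced, say the $i$-th, has $\eta_i\le H_in^{0.15}$. The denominator of $p/\eta_i$ is at most $\eta_i$. It is at least $2$, because $\ell_i$ divides $\eta_i$ but not $p$. By Lemma~\ref{L:flex}, the splitting is $n^\delta$-flexible on the other side.

We may therefore use Proposition~\ref{P:round}(b) in rounds $5$ to $8$. This gives $y^{(j)}=1$ for $j\ge5$, then $L^{(j)}=1$ for $j\ge6$, then $t^{(j)}=1$ for $j\ge7$, and finally $\eta^{(8)}=1$. In round $9$, Proposition~\ref{P:round}(c) produces a good splitting with a standard right torus. Its area is less than $2n/3$, and Corollary~\ref{C:one} completes the proof.
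\end{proof}

\begin{thebibliography}{MMY}

\bibitem[AC]{AC} N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem[Ap]{Ap} P.~Apisa, \emph{$\GL_2\R$ orbit closures in hyperelliptic components of strata}, Duke Math. J. 167 (2018).

\bibitem[ANW]{ANW} D.~Aulicino, D.-M.~Nguyen and A.~Wright, \emph{Classification of higher rank orbit closures in $\mathcal H^{\rm odd}(4)$}, J. Eur. Math. Soc. 18 (2016).

\bibitem[DU]{DU} V.~Delecroix and C.~Ulcigrai, \emph{Diagonal changes for surfaces in hyperelliptic components}, Geom. Dedicata 176 (2015).

\bibitem[Du]{Du} E.~Duryev, \emph{Teichm\"uller curves in genus two: square-tiled surfaces and modular curves}, Ph.D. thesis, Harvard University, 2018.

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

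\bibitem[HL]{HL} P.~Hubert and S.~Leli\`evre, \emph{Prime arithmetic Teichm\"uller discs in $\mathcal H(2)$}, Israel J. Math. 151 (2006).

\bibitem[Ka]{Ka} E.~Kani, \emph{Hurwitz spaces of genus 2 covers of an elliptic curve}, Collect. Math. 54 (2003).

\bibitem[LN]{LN} E.~Lanneau and D.-M.~Nguyen, \emph{Teichm\"uller curves generated by Weierstrass Prym eigenforms in genus 3 and genus 4}, J. Topol. 7 (2014).

\bibitem[Lee]{Lee} M.~Lee, \emph{Algebraically primitive Teichm\"uller curves in $\Omega\mathcal M_g(2g-2)^{\rm hyp}$}, arXiv:2609.26903.

\bibitem[MMY]{MMY} C.~Matheus, M.~M\"oller and J.-C.~Yoccoz, \emph{A criterion for the simplicity of the Lyapunov spectrum of square-tiled surfaces}, Invent. Math. 202 (2015).

\bibitem[MW]{MW} C.~Matheus and A.~Wright, \emph{Hodge--Teichm\"uller planes and finiteness results for Teichm\"uller curves}, Duke Math. J. 164 (2015).

\bibitem[Mc]{Mc} C.~McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. 333 (2005).

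\bibitem[Ng]{Ng} D.-M.~Nguyen, \emph{Parallelogram decompositions and generic surfaces in $\Hyp$}, Geom. Topol. 15 (2011).

\bibitem[NW]{NW} D.-M.~Nguyen and A.~Wright, \emph{Non-Veech surfaces in $\Hyp$ are generic}, Geom. Funct. Anal. 24 (2014).

\end{thebibliography}

\end{document}
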